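\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\diva}{\operatorname{div}_\alpha}
\newcommand{\dist}{\operatorname{dist}}

\title[Strichartz estimates and rough solutions in a physical vacuum]{Strichartz estimates on general backgrounds and rough solutions for the irrotational compressible Euler equations in a physical vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the irrotational compressible Euler equations with a physical vacuum boundary. Strichartz estimates for the linearized flow were known for two explicit backgrounds, a half-space and a spherical affine solution, above a regularity threshold imposed by gallery waves. We prove them with the same threshold for every smooth background on a bounded domain, and we reach the threshold itself for non-sharp admissible exponents with $2<q<\infty$. The proof freezes the coefficients in space along particle paths, and it also gives a partial gain on rough backgrounds. As a consequence, the nonlinear problem is locally well-posed $\frac14$ of a derivative below the Ifrim--Tataru threshold when $d\ge3$, and $\frac18$ below it when $d=2$. In particular, the initial velocity need not be Lipschitz.
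\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An isentropic gas in $\R^d$, $d\ge2$, with density $\rho$ and velocity $v$ obeys
\[
\rho_t+\nabla\cdot(\rho v)=0,\qquad \rho(v_t+v\cdot\nabla v)+\nabla\rho^{\kappa+1}=0,\qquad\kappa>0.
\]
We consider a gas which fills a moving region $\Omega_t=\{\rho>0\}$ with boundary $\Gamma_t$, in the \emph{physical vacuum} regime $\rho^\kappa\approx\dist(\cdot,\Gamma_t)$.

Ifrim and Tataru \cite{IT} proved local well-posedness more than one derivative above scaling, which is where Sobolev embeddings make the velocity Lipschitz. With a view to lowering this threshold for irrotational flows, Avadanei \cite{Av1,Av2} began the study of Strichartz estimates for the linearized equation. He proved them for two explicit backgrounds, and showed that gallery waves prevent any background from doing better. Here we prove these estimates for all smooth backgrounds, and we lower the nonlinear threshold.

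\subsection{The good variables}
With $r=\frac{\kappa+1}{\kappa}\rho^\kappa$ and $D_t=\partial_t+v\cdot\nabla$, the equations read
\begin{equation}\label{euler}
D_tr+\kappa r\nabla\cdot v=0,\qquad D_tv+\nabla r=0 .
\end{equation}
Potential flows have $v=\nabla\phi$ and $\phi_t+\frac12|\nabla\phi|^2+r=0$. The linearized potential solves the acoustic wave equation \cite{Av1}
\begin{equation}\label{wave}
D_t^2\psi+\kappa(\nabla\cdot v)D_t\psi-\nabla r\cdot\nabla\psi-\kappa r\Delta\psi=0 .
\end{equation}
Its solutions are understood in the variational, finite energy sense. Throughout,
\[
\alpha=\tfrac1\kappa-1>-1,\qquad 2k_0=d+1+\tfrac1\kappa=d+2+\alpha ,
\]
and $k_0$ is the scaling exponent. The letters $\lambda,\mu,N$ denote dyadic numbers.

\subsection{Function spaces and energies}
Let $L^2_a=L^2(r^adx)$ and, for integers $i\geq0$,
\[
|f|_{i,a}=\|r^{i/2}\nabla^if\|_{L^2_a},\qquad \|f\|_{X^i_a}=\sum_{l\le i}|f|_{l,a},\qquad \cH^i=X^i_\alpha\times X^i_{\alpha+1}.
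\]
On $\cH=\cH^0$ we use the norm $\|(s,w)\|_\cH^2=\int r^\alpha(s^2+\kappa r|w|^2)\,dx$. For real $k>0$ we have $\cH^{2k}=(\cH,\cH^{2m})_{k/m,2}$ for any integer $m>k$. These are the spaces of \cite[Section 2]{IT}, by Hardy's inequality and because real and complex interpolation agree for Hilbert couples.

\begin{definition}
A \emph{state} is a pair $U=(r,v)$ on a connected open set $\Omega$, with $r>0$ in $\Omega$ and $r=0$ on $\Gamma=\partial\Omega$. It belongs to $\cK(M)$ if
\begin{enumerate}
\item[(i)] $\Omega\subset B(0,M)$, any $x,x'\in\Omega$ are joined in $\Omega$ by a path of length at most $M|x-x'|$, and $r\ge M^{-1}\dist(\cdot,\Gamma)$;
\item[(ii)] $\|r\|_{C^{1,1/3}(\Omega)}+\|v\|_{C^{2/3}(\Omega)}\le M$.
\end{enumerate}
\end{definition}

Then $\Omega$ is a uniformly $C^{1,1/3}$ domain and $r\approx\dist(\cdot,\Gamma)$. For $k>k_0+\frac13$, the phase space $\mathbf H^{2k}$ consists of the states in $\bigcup_M\cK(M)$ with finite $\cH^{2k}$ norm. Following \cite{IT}, we say that $U_j\to U$ in $\mathbf H^{2k}$ if the $U_j$ lie in one class $\cK(M)$, the extensions of $r_j$ by zero converge uniformly to that of $r$, and for each $\varepsilon>0$ there is a smooth $V$ on $\R^d$ with
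\[
\|U-V\|_{\cH^{2k}(\Omega)}+\limsup_j\|U_j-V\|_{\cH^{2k}(\Omega_j)}\le\varepsilon .
\]
Our control parameter is $B=\|\nabla v\|_{L^\infty}+\|\nabla r\|_{C^{1/2}}$. We use the following results.

\begin{theorem}[Ifrim--Tataru \cite{IT}]\label{t:IT}
The system \eqref{euler} is locally well-posed in $\mathbf H^{2k}$ for $2k>2k_0+1$. Moreover:
\begin{enumerate}
\item[(a)] Smooth data give a smooth solution, which continues for as long as it stays in some $\cK(M)$ and $B\in L^1_t$.
\item[(b)] If a smooth solution stays in $\cK(M)$ on $[0,T]$, $T\le 1$, then for every integer $i\ge0$,
\[
\|U(t)\|_{\cH^{2i}}\le Ce^{C\int_0^tB}\,\|U(0)\|_{\cH^{2i}},\qquad C=C(M,i).
\]
\item[(c)] Solutions which stay in some $\cK(M)$ and have $v\in L^1_tC^1_x$, $B\in L^1_t$ are unique.
\end{enumerate}
\end{theorem}

These are Theorems 1--4 of \cite{IT}, with the comment after Theorem 1 there. The parameter $B$ of \cite{IT} is dominated by ours. The constants in \cite{IT} depend on a scale invariant quantity $A$, which for states in $\cK(M)$ is small on balls of radius $c(M)$. See also Liu--Luo \cite{LL}, who formulate the theory on bounded domains with H\"older control norms as in (ii).

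\subsection{Main results}
For $2\le q,p\le\infty$, set $\theta=\frac12-\frac1p$. The pair $(q,p)$ is \emph{admissible} if
\begin{equation}\label{adm}
\frac1q\le\frac{d-1}2\,\theta,\qquad\text{and then we put}\qquad 2k_c(q,p)=2d\theta+\alpha+3-\frac1q .
\end{equation}
This is the threshold found in \cite{Av1}. Note that $2k_c(q,\infty)=2k_0+1-\frac1q$.

\begin{theorem}\label{t:lin}
Let $(r,v)$ be smooth up to the boundary for $t\in[0,T]$, with $\Omega_t$ bounded and connected and $\nabla r\ne0$ on $\Gamma_t$. Assume that it solves the first equation in \eqref{euler}. Let $(q,p)$ be admissible, and assume that either
\begin{enumerate}
\item[(i)] $k>k_c(q,p)$, or
\item[(ii)] $k=k_c(q,p)$, $2<q<\infty$, and the inequality in \eqref{adm} is strict.
\end{enumerate}
Then all solutions of \eqref{wave} satisfy
\[
\|\nabla^2\psi\|_{L^q_t([0,T];L^p(\Omega_t))}\lesssim\|(D_t\psi,\nabla\psi)(0)\|_{\cH^{2k}} .
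\]
\end{theorem}

Case (i) was proved for the model $r=x_d$, $v=0$ in \cite{Av1}, and for the spherical affine solution in \cite{Av2}, in both cases for $(d,q,p)\neq(3,2,\infty)$. Case (ii) is new for these backgrounds too; see Remark \ref{r:half}. By \cite{Av2}, the estimate fails for $k_0<k<k_c$ on every smooth irrotational Euler background. So the threshold is optimal on each of them whenever $k_c>k_0$, and in particular when $p=\infty$.

\begin{theorem}\label{t:lwp}
Assume that
\[
2k>2k_0+\tfrac34\quad(d\ge3),\qquad\qquad 2k>2k_0+\tfrac78\quad(d=2).
\]
For every $M$ there are $T>0$ and $M_*$ with the following property. If $U_0=(r_0,\nabla\phi_0)\in\cK(M)$ and $\|U_0\|_{\cH^{2k}}\le M$, then \eqref{euler} has a solution $U\in C([0,T];\mathbf H^{2k})$ with data $U_0$, which stays in $\cK(M_*)$ and satisfies
\[
\sup_{t\leq T}\|U(t)\|_{\cH^{2k}}+\|B\|_{L^2(0,T)}\le M_* .
\]
It is unique in the class of Theorem \ref{t:IT}(c), and it depends continuously on $U_0$ in $\mathbf H^{2k}$, uniformly in $t$.
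\end{theorem}

\begin{remark}
To our knowledge this is the first well-posedness result for the physical vacuum problem below $2k_0+1$. The gain is half of that in the linear $L^q_tL^\infty_x$ estimates. We do not reach the limit $2k_0+\frac12$ suggested in \cite{Av1}, and we do not claim that Theorem \ref{t:lwp} is sharp.
\end{remark}

\subsection{A heuristic description of the argument}
A gallery wave with time frequency $\lambda$ and mode number $n\approx N$ has tangential frequency $\lambda^2/N$, and it moves along the boundary with speed $N/\lambda$. The lowest modes therefore stay within distance $\lambda^{-1}$ of a single particle for unit time. On such a ball the Lagrangian coefficients vary by $O(\lambda^{-1})$, which is perturbative, so we may freeze them in space.

Higher modes leave the ball in time $1/N$, and the time dependence of the coefficients mixes them at the same rate. Restarting the estimate $N$ times costs $N^{1/q}$. Their lower tangential frequency gains $N^{-(d-1)\theta}\le N^{-2/q}$, which pays for this. On rough backgrounds the same argument runs for time $\lambda^{-1/2}$, and half of the gain survives.

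\subsection{Further historical comments}
Smooth physical vacuum flows were constructed in Lagrangian coordinates by Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. Gallery waves in convex domains were studied by Ivanovici \cite{Iv}. The Laguerre description of gallery waves for \eqref{wave} and their grouping into dyadic clusters are due to Avadanei \cite{Av1}. Summing tangential dispersive estimates over modes is also the method of Bahouri--G\'erard--Xu \cite{BGX} on the Heisenberg group. It is used as well by Burq--Latocca \cite{BL} for Grushin operators, who combine it with time intervals depending on the mode.

Strichartz estimates on short time intervals were applied to quasilinear waves by Bahouri--Chemin \cite{BC} and Tataru \cite{Ta}, and to gravity water waves by Alazard--Burq--Zuily \cite{ABZ} and Ai \cite{Ai}. Theorem \ref{t:lwp} is an analogue of the latter results. The regularization on the acoustic scale, and the construction of rough solutions from smooth ones with frequency envelopes, follow the scheme of \cite{IT}.

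\subsection{An outline of the paper}
Sections \ref{s:lag} and \ref{s:reg} set up the Lagrangian form of the equation and the function space tools. Section \ref{s:gal} treats flat backgrounds which depend on time, and Section \ref{s:loc} reduces the general case to these. Theorem \ref{t:lin} is proved in Section \ref{s:lin}. Section \ref{s:rough} contains the estimates for rough backgrounds, from which Theorem \ref{t:lwp} is deduced in Section \ref{s:lwp}.

\section{The potential formulation in Lagrangian coordinates}\label{s:lag}

Let $(r,v)$ be a smooth solution of the first equation in \eqref{euler}. We write \eqref{wave} as a system and allow source terms:
\begin{equation}\label{sys}
D_t\psi+s=f,\qquad D_ts+\kappa(\nabla\cdot v)s+\kappa r^{-\alpha}\nabla\cdot(r^{\alpha+1}\nabla\psi)=g .
\end{equation}
We put $w=\nabla\psi$ and $W=(s,w)$.

Fix $t_0$. Let $\eta_t:\Omega_{t_0}\to\Omega_t$ be the flow of $v$ and $J=\det D\eta_t$, so that $r(t,\eta_t)=r(t_0)J^{-\kappa}$. Let $y\mapsto\Phi_{t_0}(y)$ parametrize a part of $\Omega_{t_0}$, and set
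\[
\Phi_t=\eta_t\circ\Phi_{t_0},\qquad J_0=|\det D\Phi_{t_0}|,\qquad z=r(t_0,\Phi_{t_0}(y)).
\]
Since $\kappa(\alpha+1)=1$, in the variables $(t,y)$ the system becomes
\begin{equation}\label{lag}
\partial_t\psi+s=f,\qquad\partial_t(hs)=L\psi+hg,\qquad L=-\diva G\nabla,
\end{equation}
where
\[
\diva H=z^{-\alpha}\nabla\cdot(z^{\alpha+1}H),\qquad h=J_0J^\kappa,\qquad G=\kappa J_0(D\Phi_t^TD\Phi_t)^{-1}.
\]

If $\Phi_{t_0}$ is the identity, then $\|W\|_\cH^2=\int z^\alpha(hs^2+zG\nabla\psi\cdot\nabla\psi)\,dy$. Differentiating in time gives
\begin{equation}\label{energy}
\frac d{dt}\|W\|_\cH\lesssim\|\nabla v\|_{L^\infty}\|W\|_\cH+\|(g,\nabla f)\|_\cH .
\end{equation}
The other choice we need is the \emph{boundary chart} at a point of $\Gamma_{t_0}$. Take this point as the origin and the inner normal as $e_d$, and let $y=(x',r(t_0,x))$. Then $y=(y',z)$ ranges over a neighborhood of $0$ in $\HH=\{z>0\}$.

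\section{Local approximation and regularization}\label{s:reg}

Fix a state in $\cK(M)$, a large integer $m$, and $a\in\{\alpha,\alpha+1\}$. For large $\lambda$, the function $\ell(x)=\lambda^{-1}(r(x)+\lambda^{-2})^{1/2}$ varies by bounded factors on the balls $B(x,C\ell(x))$. We can therefore cover the $\lambda^{-2}$-neighborhood of $\Omega$ by finitely overlapping balls of this form. Their intersections $Q$ with $\Omega$ are the \emph{cells at frequency $\lambda$}, and $Q^*$ denotes a fixed dilate, which may grow from line to line. If $x_Q$ is the center, set
\[
D_Q=1+\lambda^2r(x_Q),\qquad\ell_Q=\lambda^{-2}D_Q^{1/2},\qquad|Q|_a=\lambda^{-2(d+a)}D_Q^{a+d/2}\approx\int_Qr^a .
\]
Each cell contains an \emph{inner ball} of radius $\approx\ell_Q$ at distance $\gtrsim\ell_Q$ from $\Gamma$. Let $T_Qf$ be the Taylor polynomial of $f$ of degree less than $2m$, averaged over this ball. Then $\|T_Qf\|_{L^\infty(Q^*)}\lesssim|Q|_a^{-1/2}\|f\|_{L^2_a(Q)}$.

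\begin{lemma}\label{l:cell}
For $i\le2$,
\begin{equation}\label{taylor}
\|\nabla^i(f-T_Qf)\|_{L^\infty(Q)}\lesssim\ell_Q^{-i}|Q|_a^{-1/2}\lambda^{-2m}|f|_{2m,a;Q^*}.
\end{equation}
Consequently, if $\|f\|_{L^2_a}+\lambda^{-2m}\|f\|_{X^{2m}_a}\le1$, there are $\varepsilon_Q$ with $\sum\varepsilon_Q^2\lesssim1$ such that
\begin{equation}\label{bern}
\|\nabla^if\|_{L^p(Q)}\le\varepsilon_Q\,\lambda^{2i+a+2d\theta}D_Q^{-(i+a+d\theta)/2},\qquad i\le2,\quad 2\le p\le\infty .
\end{equation}
\end{lemma}

\begin{proof}
Rescale $Q$ to unit size. If $D_Q$ is large, then $r$ is essentially constant on $Q^*$ and $\lambda^{-2m}r^m\approx\ell_Q^{2m}$, so \eqref{taylor} is the Bramble--Hilbert lemma.

If $D_Q\lesssim1$, apply Hardy's inequality repeatedly to $f-T_Qf$, trading one derivative for one power of the distance to $\Gamma$ each time. Together with Bramble--Hilbert in the interior, this bounds $m-O(1)$ unweighted derivatives in $L^2$, hence the $C^2$ norm. Finally, \eqref{bern} follows from \eqref{taylor} and the bound for $T_Qf$.
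\end{proof}

For $0<k<m$ define
\begin{equation}\label{env}
c_\lambda(U)=\lambda^{2k}\inf_{U=U'+U''}\big(\|U'\|_\cH+\lambda^{-2m}\|U''\|_{\cH^{2m}}\big).
\end{equation}
Then $c_{2\lambda}\approx c_\lambda$ and $\|c\|_{\ell^2}\lesssim\|U\|_{\cH^{2k}}$. We also use the $J$-method of interpolation \cite[Chapter 3]{BeL}: if $\varrho>0$ and $0<\vartheta<1$, then
\begin{equation}\label{J}
\Big\|\sum F_\lambda\Big\|^2_{(A_0,A_1)_{\vartheta,2}}\lesssim\sum_\lambda\big(\lambda^{\vartheta\varrho}\|F_\lambda\|_{A_0}+\lambda^{(\vartheta-1)\varrho}\|F_\lambda\|_{A_1}\big)^2 .
\end{equation}

The next lemma is a version of the regularization in \cite{IT} which preserves gradients.

\begin{lemma}\label{l:reg}
Let $U=(f,\nabla\phi)\in\cH^{2k}$ and $c_\lambda=c_\lambda(U)$. For large $\lambda$ there are $U_\lambda=(f_\lambda,\nabla\phi_\lambda)$, smooth in the $\lambda^{-2}$-neighborhood of $\Omega$, such that $U_\lambda\to U$ in $\cH$ and
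\begin{gather}
\|U_{2\lambda}-U_\lambda\|_{\cH^i}\lesssim_i\lambda^{i-2k}c_\lambda\quad(i\ge0),\qquad\|U_\lambda\|_{\cH^i}\lesssim_i\lambda^{i-2k}c_\lambda\quad(i\ge2m),\label{reg1}\\
|\nabla^i(f_{2\lambda}-f_\lambda)|+\lambda^{-1}|\nabla^{i+1}(\phi_{2\lambda}-\phi_\lambda)|\lesssim_i\lambda^{2i+d+\alpha-2k}c_\lambda\quad(i\geq0).\label{reg2}
\end{gather}
The norms in \eqref{reg1} may also be taken with respect to any state in $\cK(CM)$ whose defining function is within $o(\lambda^{-2})$ of $r$.
\end{lemma}

\begin{proof}
Let $\chi_Q$ be a partition of unity on the scale $\ell_Q$, and set $f_\lambda=\sum\chi_QT_Qf$. Put $\varepsilon_Q=\|f-T_Qf\|_{L^2_\alpha(Q^*)}$. Splitting $U$ as in \eqref{env} and using \eqref{taylor} gives $\|\varepsilon_Q\|_{\ell^2}\lesssim\lambda^{-2k}c_\lambda$.

Let $Q'$ be a neighboring cell at frequency $\lambda$ or $2\lambda$. Then $T_{Q'}f-T_Qf=T_{Q'}(f-T_Qf)$ is a polynomial of size $O(|Q|_\alpha^{-1/2}\varepsilon_Q)$. Hence, on the ball defining $Q$,
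\begin{equation}\label{cellreg}
|\nabla^i(f_\lambda-T_Qf)|+|\nabla^i(f_{2\lambda}-T_Qf)|\lesssim_i\ell_Q^{-i}|Q|_\alpha^{-1/2}\varepsilon_Q .
\end{equation}

For the second component set $\phi_\lambda=\sum\chi_QT_Q^+\phi$, where $T_Q^+$ is the averaged Taylor polynomial of degree $2m$. Then $\nabla T^+_Q\phi=T_Q\nabla\phi$. Apply Poincar\'e's inequality to $\phi-T^+_Q\phi$ on a connected interior subset of $Q^*$ which contains the neighboring inner balls. This gives
\[
|T^+_{Q'}\phi-T^+_Q\phi|\lesssim\ell_Q|Q|_{\alpha+1}^{-1/2}\|\nabla\phi-T_Q\nabla\phi\|_{L^2_{\alpha+1}(Q^*)} .
\]
So \eqref{cellreg} also holds for $\nabla\phi_\lambda$, with $\alpha+1$ in place of $\alpha$.

The convergence, \eqref{reg2} and \eqref{reg1} follow from \eqref{cellreg}. For the second bound in \eqref{reg1} we use $\nabla^{2m}T_Q=0$, and we interpolate the lower order terms with $\|U_\lambda\|_\cH\lesssim\|U\|_\cH\le\lambda^{2m-2k}c_\lambda$. The only properties of the weight used are $r\lesssim\lambda^2\ell_Q^2$ and $\int r^a\lesssim|Q|_a$ on each ball, which proves the last assertion.
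\end{proof}

\section{Whispering gallery modes on time dependent flat backgrounds}\label{s:gal}

In this section the domain is $\HH$, the weight is $z$, and $\|\cdot\|$ is the norm of $L^2_\alpha$. Let $h_0(t)$ be a scalar and $G_0(t)$ a symmetric matrix, both uniformly positive, bounded and Lipschitz. Put $L_0=-\diva G_0\nabla$, and define a vector $b(t)$ and a Euclidean norm $|\cdot|_t$ by
\[
G_0\zeta\cdot\zeta=G_0^{dd}\big((\zeta_d+b\cdot\zeta')^2+|\zeta'|_t^2\big).
\]
The functions $\mathcal L_n(x)=(n!/\Gamma(n+\alpha+1))^{1/2}e^{-x/2}L_n^\alpha(x)$ form an orthonormal basis of $L^2(x^\alpha dx)$. After a Fourier transform in $y'$, with dual variable $\xi$, the operator $L_0$ has the orthonormal eigenbasis and eigenvalues
\[
e_n(t,\xi,z)=(2|\xi|_t)^{\frac{\alpha+1}2}e^{-izb\cdot\xi}\mathcal L_n(2|\xi|_tz),\qquad\sigma_n^2=G_0^{dd}(2n+\alpha+1)|\xi|_t .
\]
By the Laguerre recurrences \cite[Section 5.1]{Sz}, $x\mathcal L_n$ and $x\mathcal L_n'$ are combinations of $\mathcal L_{n-1},\mathcal L_n,\mathcal L_{n+1}$ with coefficients $O(n+1)$. Therefore
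\begin{equation}\label{tri}
z|\xi|e_n\ \text{ and }\ \partial_te_n\ \text{ are of the form }\sum_{|l|\le1}O(n+1)\,e_{n+l}.
\end{equation}

Write $F_n(t,\xi)$ for the coefficients of $F$ in this basis. For $\mu\in2^{\mathbb Z}$ and $N\ge1$, let $P_{\mu,N}$ be the orthogonal projection onto
\[
\{(n,\xi):\ \mu^2\le(n+1)|\xi|<4\mu^2,\quad N\le n+1<2N\}.
\]
There $\sigma_n\approx\mu$ and $|\xi|\approx\mu^2/N$. Set $P_\mu=\sum_NP_{\mu,N}$ and $\tilde P_\mu=P_{\mu/2}+P_\mu+P_{2\mu}$.

\begin{lemma}\label{l:spec}
Let $F,H\in C_c^\infty(\overline\HH)$. For all $i\geq0$ we have $\|L_0^{i/2}F\|\approx|F|_{i,\alpha}$, and so $\|P_\mu F\|\lesssim\mu^{-i}|F|_{i,\alpha}$. For even $i$,
\begin{equation}\label{spec}
\|P_\mu\diva H\|\lesssim\mu^{1-i}|H|_{i,\alpha+1},\qquad\|P_{\mu,N}(zH)\|\lesssim N\mu^{-1-i}|H|_{i,\alpha+1}.
\end{equation}
\end{lemma}

\begin{proof}
Hardy's inequality $\|F\|_{L^2_a}\lesssim\|\partial_zF\|_{L^2_{a+2}}$, valid for $a>-1$, gives $|\diva H|_{i,\alpha}\lesssim|H|_{i+1,\alpha+1}$. Hence $|L_0F|_{i,\alpha}\lesssim|F|_{i+2,\alpha}$. Since $\|L_0^{1/2}F\|\approx|F|_{1,\alpha}$, we obtain $\|L_0^{i/2}F\|\lesssim|F|_{i,\alpha}$.

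For the converse let $\mathcal D=\partial_z+\sqrt{-1}\,b\cdot\xi+|\xi|_t$. Since $(L_n^\alpha)'=-L_{n-1}^{\alpha+1}$, the function $\mathcal D^le_n$ is $O(((n+1)|\xi|)^{l/2})$ times the $(n-l)$-th basis vector for the parameter $\alpha+l$. Using \eqref{tri} for that basis, we find for $l\le i$
\[
\int z^{\alpha+i}|\xi|^{2(i-l)}|\mathcal D^l\hat F|^2dz=|\xi|^{i-l}\big\langle(z|\xi|)^{i-l}\mathcal D^l\hat F,\mathcal D^l\hat F\big\rangle_{L^2_{\alpha+l}}\lesssim\sum_n((n+1)|\xi|)^i|F_n|^2 .
\]
This proves $|F|_{i,\alpha}\lesssim\|L_0^{i/2}F\|$.

For $i=0$, \eqref{spec} is dual to
\[
\|z^{1/2}\nabla P_\mu F\|\lesssim\mu\|F\|,\qquad \|z^{1/2}P_{\mu,N}F\|\lesssim N\mu^{-1}\|F\|,
\]
and the second of these follows from \eqref{tri}. For $i>0$, the first bound in \eqref{spec} follows from what we have proved. The second follows by induction from
\[
L_0(zH)=zH'-(\alpha+1)G_0^{dd}H,\qquad H'=L_0H-2(G_0\nabla H)_d,
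\]
because $|H'|_{i,\alpha+1}+|H|_{i+1,\alpha}\lesssim|H|_{i+2,\alpha+1}$ by Hardy's inequality.
\end{proof}

\begin{lemma}\label{l:prof}
Let $n+1\approx N$, $|\xi|\approx\mu^2/N$ and $0\le l\le j$. Then
\[
|\xi|^{j-l}\|\partial_z^le_n\|_{L^2(dz)}\lesssim\mu^{2j+\alpha}N^{-1/2}\qquad\text{for }j\ge2 .
\]
For $j=1$ the same holds with an extra factor $N^{\alpha_-/2}$, where $\alpha_-=\max(-\alpha,0)<1$.
\end{lemma}

\begin{proof}
The generating function of the Laguerre polynomials gives $L_n^a=\sum_{i\le n}\binom{a+i-1}iL^0_{n-i}$. By orthogonality,
\[
\int_0^\infty e^{-x}|L_n^a|^2dx\lesssim\sum_{i\le n}(1+i)^{2a-2}.
\]
The derivatives of $e^{-x/2}L_n^\alpha$ of order at most $j$ are combinations of $e^{-x/2}L^{\alpha+l}_{n-l}$ with $l\le j$. Their squared $L^2(dx)$ norms are thus $O(N^{2\alpha+2j-1})$ if $j\ge2$, and $O(N^{2\alpha+1+\alpha_-})$ if $j=1$. Normalization contributes $N^{-\alpha}$ and rescaling contributes $|\xi|^{2j+\alpha}$. For $j\geq2$ the product is $(N|\xi|)^{2j+\alpha}N^{-1}$, as claimed, and $j=1$ is the same.
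\end{proof}

We now consider a finite family $(u^\nu,\pi^\nu)$ of solutions to
\begin{equation}\label{flat}
\partial_tu=-h_0^{-1}\pi+F_1,\qquad\partial_t\pi=L_0u+F_2
\end{equation}
on a time interval $I$. Each has its own coefficients, subject to uniform bounds. We omit $\nu$, and \emph{every spatial norm includes an $\ell^2$ sum over $\nu$}. Define
\begin{equation}\label{Emu}
E_\mu=\sup_{t\in I}\|(\mu\tilde P_\mu u,\tilde P_\mu\pi)\|+\sup_N\ \sup_{I'\subset I,\ |I'|=|I|/N}\ \int_{I'}\|(\mu P_{\mu,N}F_1,P_{\mu,N}F_2)\|\,dt .
\end{equation}

\begin{proposition}\label{p:flat}
Let $(q,p)$ be admissible, with $q<\infty$ and $(d,q,p)\ne(3,2,\infty)$. Let $|I|$ be less than a small constant depending on the bounds for $h_0,G_0$. Then
\[
\|\nabla^2P_\mu u\|_{L^q(I;L^p)}+\mu^{-1}\|\nabla^2P_\mu\pi\|_{L^q(I;L^p)}\lesssim\mu^{2k_c}E_\mu .
\]
If $p=\infty$, the same bound holds for $\mu\|\nabla P_\mu\pi\|_{L^q(I;L^\infty)}$.
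\end{proposition}

\begin{proof}
Fix $N$ and restrict $(n,\xi)$ to the range of $P_{\mu,N}$. Let
\[
\omega_n=h_0^{-1/2}\sigma_n,\qquad a_n^\pm=\sigma_nu_n\pm ih_0^{-1/2}\pi_n .
\]
Then $(\partial_t\mp i\omega_n)a_n^\pm=\rho_n^\pm$, where by \eqref{tri}
\[
|\rho_n^\pm|\lesssim N\sum_{|l|\le1}(\mu|u_{n+l}|+|\pi_{n+l}|)+\mu|F_{1,n}|+|F_{2,n}| .
\]
Split $I$ into $N$ equal intervals $I'$. On each of them
\begin{equation}\label{halfwave}
\|a^\pm\|_{L^\infty(I';\ell^2_nL^2_\xi)}+\int_{I'}\big(N\|a^\pm\|_{\ell^2_nL^2_\xi}+\|\rho^\pm\|_{\ell^2_nL^2_\xi}\big)dt\lesssim E_\mu .
\end{equation}

\emph{Tangential dispersion.} The symbol $\omega_n(t,\xi)$ is $(2n+\alpha+1)^{1/2}$ times $(G_0^{dd}|\xi|_t/h_0)^{1/2}$. The Hessian of $|\xi|_t^{1/2}$ is nondegenerate. As $I$ is short, any time average of $(G_0^{dd}|\xi|_t/h_0)^{1/2}$ has a uniformly nondegenerate Hessian on a fixed annulus. With $\chi_0$ an annular cutoff, stationary phase gives
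\[
\Big|\int e^{iy'\cdot\xi\pm i\int_{t'}^t\omega_n}\chi_0(N\xi/\mu^2)\,d\xi\Big|\lesssim(\mu^2/N)^{d-1}(1+\mu|t-t'|)^{-\frac{d-1}2}.
\]
The theorem of Keel and Tao \cite{KT} states that a uniformly $L^2$ bounded propagator with $L^1\to L^\infty$ decay $(1+|t-t'|)^{-\sigma}$ maps $L^2$ to $L^qL^p$ when $q,p\ge2$, $\frac1q\le\sigma\theta$ and $(q,p,\sigma)\ne(2,\infty,1)$. We rescale, and apply Duhamel's formula and Minkowski's inequality. For every $V(t,y',z)$ with tangential frequency $|\xi|\approx\mu^2/N$ we obtain
\begin{equation}\label{tang}
\|V\|_{L^q(I';L^p_{y'}L^2_z)}\lesssim\Big(\frac{\mu^2}N\Big)^{(d-1)\theta}\mu^{-\frac1q}\big(\|V(t_{I'})\|_{L^2}+\|(\partial_t\mp i\omega_n)V\|_{L^1(I';L^2)}\big).
\end{equation}
Here $t_{I'}$ is the left endpoint of $I'$, and the norms are unweighted.

\emph{The normal variable.} Recall that $u_n=(a_n^++a_n^-)/2\sigma_n$. So a derivative of order $j$ of $P_{\mu,N}u$ is a sum over $n$ and $\pm$ of terms $V_n$ with
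\[
\hat V_n=a_n^\pm Y_n,\qquad Y_n=(2\sigma_n)^{-1}(i\xi)^{\beta}\partial_z^le_n,\qquad|\beta|+l=j .
\]
For $j\ge2$, Lemma \ref{l:prof} and \eqref{tri} give
\[
\|Y_n\|_{L^2(dz)}+N^{-1}\|\partial_tY_n\|_{L^2(dz)}\lesssim\mu^{2j+\alpha-1}N^{-1/2}.
\]
Apply \eqref{tang} to each $V_n$. Sum in $n$ by Cauchy--Schwarz, which cancels the factor $N^{-1/2}$. Then sum in $\nu$ by Minkowski's inequality and use \eqref{halfwave}. The result is
\[
\|\nabla^jP_{\mu,N}u\|_{L^q(I';L^p_{y'}L^2_z)}\lesssim\mu^{2j+\alpha-1+2(d-1)\theta-\frac1q}N^{-(d-1)\theta}E_\mu .
\]
We combine the cases $j=2,3$ by means of $\|F\|_{L^p_z}\lesssim\|F\|_{L^2_z}^{1-\theta}\|\partial_zF\|_{L^2_z}^\theta$, and add the $q$-th powers over the $N$ intervals:
\[
\|\nabla^2P_{\mu,N}u\|_{L^q(I;L^p)}\lesssim\mu^{2k_c}N^{\frac1q-(d-1)\theta}E_\mu\le\mu^{2k_c}N^{-\frac1q}E_\mu .
\]
This is summable in $N$.

For $\pi$ the factor $\sigma_n^{-1}$ is replaced by $h_0^{1/2}$. For $\nabla\pi$ with $p=\infty$ we combine $j=1,2$. The power of $N$ is then $\frac{\alpha_-}4+\frac1q-\frac{d-1}2\le\frac{\alpha_--(d-1)}4<0$, so the sum again converges.
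\end{proof}

\section{Localization near the boundary}\label{s:loc}

Let the background be smooth and stay in $\cK(M)$ on $I=[t_0,t_1]$, with $\int_I\|\nabla v\|_{L^\infty}\le1$. Let $\Lambda$ be large, and let
\[
\Lambda^{-1/2}\le\tau\le1,\qquad|I|\le\tau,\qquad\delta=\tau/\Lambda,\qquad R=[-3\delta,3\delta]^{d-1}\times[0,3\delta].
\]
Choose a maximal $c\delta$-separated set of points $x_\nu\in\Gamma_{t_0}$, and take the boundary chart at each. The images of $R$ overlap finitely, and those of $\frac13R$ cover $\{r(t_0)\le c\delta\}$.

Let $\chi$ be a cutoff on the scale $\delta$, supported in $R$ and equal to $1$ on $\frac23R$. A bar denotes the average over $R$ with respect to $z^\alpha dy$. Given a solution of \eqref{sys}, define in each chart
\begin{equation}\label{loc}
u=\chi(\psi-\bar\psi),\qquad\pi=\chi hs .
\end{equation}

\begin{lemma}\label{l:loc}
Suppose that in each chart there are $h_0(t),G_0(t)$ as in Section \ref{s:gal} with
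\begin{equation}\label{osc}
|h-h_0|+|G-G_0|\lesssim(\tau\Lambda)^{-1}\quad\text{on }I\times R .
\end{equation}
Then the functions \eqref{loc} solve \eqref{flat}, with
\[
E_\mu\lesssim\Big(\frac\mu\Lambda+\frac\Lambda\mu\Big)\big(\|W\|_{L^\infty(I;\cH)}+\|(g,\nabla f)\|_{L^1(I;\cH)}\big).
\]
If in addition $\tau=1$ and $f=g=0$, then for every even $i$
\[
E_\mu\lesssim\Big(\frac\Lambda\mu\Big)^i\Big(\frac\mu\Lambda+\frac\Lambda\mu\Big)\sum_{l\le i}\Lambda^{-l}\|W\|_{L^\infty(I;\cH^l)} .
\]
Only in the second bound does the constant depend on higher derivatives of the background.
\end{lemma}

\begin{proof}
We prove both bounds together, taking $i=0$ for the first. From \eqref{lag},
\begin{align*}
F_1&=\chi(h/h_0-1)s+\chi\bar s+\chi(f-\bar f),\\
F_2&=-\diva\big(\chi(G-G_0)\nabla\psi\big)+z\nabla\chi\cdot(G+G_0)\nabla\psi-(\psi-\bar\psi)L_0\chi+\chi hg .
\end{align*}
Hardy's and Poincar\'e's inequalities give, after scaling,
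\[
\|\psi-\bar\psi\|_{L^2_\alpha(R)}\lesssim\delta^{1/2}\|\nabla\psi\|_{L^2_{\alpha+1}(R)} .
\]
Let $\mathcal E=\sum_{l\le i}\Lambda^{-l}(|s|_{l,\alpha;R}+|\nabla\psi|_{l,\alpha+1;R})$. Let $\zeta$ be supported in $R$, with $|\nabla^l\zeta|\lesssim\delta^{-l}$ up to the order appearing in each term below. Since $z\lesssim\delta$ on $R$ and $\delta^{-1/2}\le\Lambda$, the Leibniz rule yields
\[
|\zeta s|_{i,\alpha}+|\zeta\nabla\psi|_{i,\alpha+1}+|\zeta(\psi-\bar\psi)|_{i+1,\alpha}+\delta|\bar s|\,|\chi|_{i+2,\alpha}\lesssim\Lambda^i\mathcal E .
\]
This applies to $\chi$, $\chi h$, $\tau\Lambda\chi(h/h_0-1)$, $\tau\Lambda\chi(G-G_0)$, $\delta(G+G_0)\nabla\chi$ and $\delta L_0\chi$. When $i=0$, no derivatives of $h$ or $G$ are needed.

By Lemma \ref{l:spec}, the first term in \eqref{Emu} is $O((\Lambda/\mu)^i\sup_t\mathcal E)$. The same lemma bounds the contributions to $\|(\mu P_{\mu,N}F_1,P_{\mu,N}F_2)\|$ by $(\Lambda/\mu)^i\mathcal E$ times the following factors:
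\begin{itemize}
\item $\mu/(\tau\Lambda)$ for the first terms of $F_1$ and $F_2$;
\item $1/(\mu\delta)$ for $\chi\bar s$ and for $(\psi-\bar\psi)L_0\chi$;
\item $N/(\mu\delta)$ for the second term of $F_2$.
\end{itemize}
The terms with $f$ and $g$ contribute $O(\|(g,\nabla f)\|_\cH)$. Now integrate over an interval of length at most $\tau/N$, and sum over the finitely overlapping charts.
\end{proof}

\section{Proof of Theorem \ref{t:lin}}\label{s:lin}

We first record that regularity propagates on a smooth background.

\begin{lemma}\label{l:prop}
Under the hypotheses of Theorem \ref{t:lin}, smooth data give a smooth solution of \eqref{wave}, and $\|W(t)\|_{\cH^i}\lesssim_i\|W(0)\|_{\cH^i}$ for all $i$.
\end{lemma}

\begin{proof}
Use \eqref{lag} on $\Omega_0$, and write $X^i=X^i_\alpha$. We claim that if $\psi\in X^1$ and $L\psi\in X^i$ in the variational sense, then
\begin{equation}\label{ell}
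\|\psi\|_{X^{i+2}}\lesssim\|L\psi\|_{X^i}+\|\psi\|_{X^1}.
\end{equation}
In the interior this is classical. By Lemma \ref{l:spec} and density, $1+L_0:X^{l+2}(\HH)\to X^l(\HH)$ is an isomorphism for each $l$. In a boundary chart, dilate a ball of radius $\varepsilon$ to unit size. There $G$ agrees with a matrix $G'$ such that $G'-G(0)$ has compact support and is $O(\varepsilon)$ in $C^{i+2}$. By a Neumann series, $1-\diva G'\nabla$ is an isomorphism between the same spaces for $l\le i$, and its inverse gives the variational solution. The commutator of $L$ with a cutoff maps $X^{l+1}$ to $X^l$. So \eqref{ell} follows by induction on nested balls.

The formal time derivatives of $\psi$ at $t=0$ are smooth, so they lie in the form domain $X^1$. The variational solution is therefore smooth in time with values in $X^1$ \cite[Sections 29--30]{Wl}, and then smooth in space by \eqref{ell}.

Subtract a constant so that $\psi(0)$ has mean zero, and set $\mathcal E_i=\sum_{l\le i+1}\|\partial_t^l\psi\|_{X^{i+1-l}}$. The equation and \eqref{ell} give
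\[
\mathcal E_i\lesssim\|\partial_t^{i+1}\psi\|_{X^0}+\|\partial_t^i\psi\|_{X^1}+\mathcal E_{i-1},\qquad\mathcal E_i(0)\lesssim\|W(0)\|_{\cH^i}.
\]
Moreover, $\partial_t^i\psi$ solves the wave equation with a source of size $O(\mathcal E_i)$ in $X^0$. We conclude by the energy estimate, Gronwall's inequality and induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lin}]
Let $(q,p)$ be admissible with $(d,q,p)\ne(3,2,\infty)$. We first show that, for large $\lambda$,
\begin{equation}\label{dyad}
\|W\|_{L^\infty\cH^i}\lesssim_i\lambda^i\ \text{ for all }i\quad\Longrightarrow\quad\|\nabla^2\psi\|_{L^qL^p}\lesssim\lambda^{2k_c}.
\end{equation}
By \eqref{bern},
\[
\|\nabla w\|_{L^p(Q)}\le\varepsilon_Q\lambda^{2k_c+\frac1q}D_Q^{-1/2},\qquad\|w\|_{L^p}\lesssim\lambda^{2k_c+\frac1q-2}.
\]
This proves \eqref{dyad} if $q=\infty$. If $q<\infty$, it handles the region $r\gtrsim\lambda^{-1}$, where $D_Q\gtrsim\lambda$.

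For the remaining region, split $[0,T]$ into $O(1)$ short intervals. Apply Lemma \ref{l:loc} with $\tau=1$, $\Lambda=\lambda$ and $(h_0,G_0)(t)=(h,G)(t,0)$. Condition \eqref{osc} holds because $h$ and $G$ are Lipschitz. We get $E_\mu\lesssim\lambda/\mu$ for $\mu\le\lambda$, and $E_\mu\lesssim_i(\lambda/\mu)^{i-1}$ for $\mu\ge\lambda$. Since $2k_c>1$, Proposition \ref{p:flat} gives
\[
\|\nabla^2u\|_{L^qL^p}\lesssim\sum_\mu\mu^{2k_c}E_\mu\lesssim\lambda^{2k_c}.
\]
On $\frac13R$ we have $|\nabla_x^2\psi|\lesssim|\nabla_y^2u|+|w|$. This proves \eqref{dyad}.

Now decompose the data by Lemma \ref{l:reg}. By Lemma \ref{l:prop}, $\psi=\sum\psi^\lambda$, where the $\psi^\lambda$ are smooth solutions with $\|W^\lambda\|_{L^\infty\cH^i}\lesssim_i\lambda^{i-2k}c_\lambda$. In case (i) we sum \eqref{dyad}. The pair excluded above follows from a slightly larger $q$ by H\"older's inequality.

In case (ii), choose admissible pairs $(q_0,p)$ and $(q_1,p)$ with $2<q_0<q<q_1$. By \eqref{dyad}, the functions $F_\lambda(t)=\|\nabla^2\psi^\lambda(t)\|_{L^p}$ satisfy
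\[
\|F_\lambda\|_{L^{q_j}}\lesssim\lambda^{\frac1q-\frac1{q_j}}c_\lambda,\qquad j=0,1 .
\]
By \eqref{J} with $\varrho=\frac1{q_0}-\frac1{q_1}$, their sum has norm $O(\|c\|_{\ell^2})$ in $L^{q,2}\subset L^q$.
\end{proof}

\begin{remark}\label{r:half}
For the half-space model of \cite{Av1} no localization is needed. We have $h_0=1$, $G_0=\kappa\,\mathrm{Id}$ and $F_1=F_2=0$, and $P_\mu$ commutes with the flow. Lemma \ref{l:spec} and \eqref{env} give $E_\mu\lesssim\min(\|W(0)\|_\cH,\mu^{-2k}c_\mu)$. So Proposition \ref{p:flat} and the last two paragraphs prove (i) for $q<\infty$, and (ii), in that model as well.
\end{remark}

\section{Strichartz estimates on rough backgrounds}\label{s:rough}

For $W=(s,w)$ set
\[
S_\lambda(W)=\|\nabla w\|_{L^\infty}+\lambda\|\nabla s\|_{L^\infty}+\lambda^{-1}\|\nabla^2s\|_{L^\infty}.
\]
By interpolation, this dominates $\|\nabla w\|_{L^\infty}+\|\nabla s\|_{C^{1/2}}$.

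\begin{proposition}\label{p:rough}
Let $(r,v)$ be a smooth solution of the first equation in \eqref{euler} on $[0,T]$, $T\le1$. Assume that it stays in $\cK(M)$ and that $\int_0^T\|\nabla v\|_{L^\infty}\le1$. Let $(q,\infty)$ be admissible, with $q<\infty$ and $(d,q)\ne(3,2)$. Let $\varepsilon>0$ and $m\ge m(\varepsilon)$. If $\lambda$ is large and a solution of \eqref{sys} satisfies
\[
\|W\|_{L^\infty\cH}+\lambda^{-2m}\|W\|_{L^\infty\cH^{2m}}+\|(g,\nabla f)\|_{L^1\cH}\le1,
\]
then
\[
\|S_\lambda(W)\|_{L^q(0,T)}\lesssim\lambda^{2k_0+1-\frac1{2q}+\varepsilon}.
\]
The constant depends on the background only through $M$.
\end{proposition}

\begin{proof}
Take $\varepsilon$ small, and set
\[
\lambda_1=\lambda^{1+\varepsilon},\qquad\Lambda=\lambda^{1+2\varepsilon},\qquad\tau=\Lambda^{-1/2},\qquad\delta=\Lambda^{-3/2}.
\]
After renaming $\varepsilon$, it suffices to bound $S_\Lambda(W)$ in $L^q$ by $\Lambda^{2k_0+1-1/(2q)}$. Below, $C$ is independent of $m$. By \eqref{bern} at frequency $\Lambda$,
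\begin{equation}\label{sup}
\|\nabla^is\|_{L^\infty}+\Lambda^{-1}\|\nabla^iw\|_{L^\infty}\lesssim\Lambda^{2i+2k_0-2},\qquad i\le2 .
\end{equation}
Where $r\gtrsim\delta$ we have $D_Q\gtrsim\Lambda^{1/2}$. For $i\ge1$, \eqref{bern} then improves \eqref{sup} by a factor $\Lambda^{-1/4}$, which is enough.

To treat the boundary layer, divide $[0,T]$ into $O(\tau^{-1})$ intervals $I=[t_0,t_1]$ with
\[
|I|\le\tau,\qquad\int_I\|\nabla v\|_{L^\infty}\le\tau .
\]
Use the charts of Section \ref{s:loc} on each. We have $D\eta_t=\mathrm{Id}+O(\tau)$, and $\nabla r(t_0)$ varies by $O(\delta^{1/3})=O(\tau)$ on each box. Hence $D\Phi_t=A+O(\tau)$ on $I\times R$, where $A=D\Phi_{t_0}(0)$. Since $\tau=(\tau\Lambda)^{-1}$, condition \eqref{osc} holds with the constant coefficients $(h_0,G_0)=(h,G)(t_0,0)$. Lemma \ref{l:loc} gives $E_\mu\lesssim\Lambda/\mu$ for $\mu\le\Lambda$. As $2k_c(q,\infty)>3$, Proposition \ref{p:flat} yields
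\begin{equation}\label{low}
\|\Sigma\|_{L^q(I)}\lesssim\Lambda^{2k_0+1-\frac1q},
\end{equation}
where
\[
\Sigma(t)=\sum_{\mu\le\Lambda}\big(\|\nabla^2P_\mu u\|_{L^\infty}+\Lambda\|\nabla P_\mu\pi\|_{L^\infty}+\Lambda^{-1}\|\nabla^2P_\mu\pi\|_{L^\infty}\big).
\]

We have no uniform control of higher derivatives of $\Phi_t$, so we return to Eulerian coordinates through local averages. Fix $t\in I$ and $y_0=(y_0',z_0)\in\frac13R$, and put
\[
x_0=\Phi_t(y_0),\qquad\Theta(y)=x_0+A(y-y_0),\qquad\ell=\lambda_1^{-1}(z_0+\lambda_1^{-2})^{1/2}.
\]
Then $\Lambda^{-2}\le\ell\ll\delta$. Choose $\varphi_0\in C_c^\infty(B(2e_d,1))$ with $\int\varphi_0P=P(0)$ for all polynomials $P$ of degree less than $2m$. Let $\varphi(y)=\ell^{-d}\varphi_0((y-y_0)/\ell)$. On its support, $\chi=1$ and $|\Phi_t-\Theta|\lesssim\tau\ell$, while $\Phi_t(y)$ is at distance $\gtrsim\ell$ from $\Gamma_t$. We make three comparisons.

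First, \eqref{taylor} at frequency $\lambda_1$ gives
\[
\int\nabla(w\circ\Theta)\,\varphi\,dy=\nabla w(x_0)A+O\big(\Lambda^C(\lambda/\lambda_1)^{2m}\big).
\]

Second, on the support of $\varphi$,
\[
\nabla u=D\Phi_t^T\,w\circ\Phi_t=A^Tw\circ\Theta+O\big(\tau\|w\|_{L^\infty}+\tau\ell\|\nabla w\|_{L^\infty}\big).
\]
We integrate this against $\nabla\varphi$. By \eqref{sup}, the error contributes $O(\tau\Lambda^{2k_0+1})$.

Third, let $P_{>\Lambda}=\sum_{\mu>\Lambda}P_\mu$. Each application of $L_0$ to $z^{-\alpha}\nabla^2\varphi$ costs $(z_0+\ell)\ell^{-2}\lesssim\lambda_1^2$. Therefore
\[
\Big|\int\nabla^2P_{>\Lambda}u\;\varphi\,dy\Big|\lesssim\|u\|\,\Lambda^{-2m}\|L_0^m(z^{-\alpha}\nabla^2\varphi)\|\lesssim\Lambda^C(\lambda_1/\Lambda)^{2m}.
\]

For $m$ large the first and third errors are $O(1)$, and so
\[
|\nabla w(x_0)|\lesssim\Sigma(t)+\tau\Lambda^{2k_0+1}.
\]
The same three steps apply to $s$. In the second we use
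\[
\pi=h_0\,s\circ\Theta+O\big(\tau\|s\|_{L^\infty}+\tau\ell\|\nabla s\|_{L^\infty}\big),
\]
and integrate against $\nabla\varphi$ and $\nabla^2\varphi$. This gives the same bound for $\Lambda|\nabla s(x_0)|$ and $\Lambda^{-1}|\nabla^2s(x_0)|$.

Since $\tau\le\Lambda^{-1/q}$, the boundary layer part of $S_\Lambda(W)$ obeys \eqref{low} on each $I$. Summing $q$-th powers over the intervals costs $\tau^{-1/q}=\Lambda^{1/(2q)}$.
\end{proof}

\section{Proof of Theorem \ref{t:lwp}}\label{s:lwp}

Put $\gamma=k-k_0$. Choose $q$ as in Proposition \ref{p:rough} and $\varepsilon>0$ so that
\begin{equation}\label{gap}
2\gamma\ge1-\frac1{2q}+2\varepsilon>\frac34 .
\end{equation}
This is possible with $q=4$ if $d=2$, with $q$ close to $2$ if $d=3$, and with $q=2$ if $d\ge4$. We then fix $m$ large, and an order of differentiability $n\gg m$. Exponents denoted by $C$ depend on neither. A quantity is \emph{negligible} if it is $O(\lambda^{C-n/2})$.

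We need to compare solutions which live on slightly different domains. The following lemma allows this.

\begin{lemma}\label{l:thin}
Let $\Omega$ be the domain of a state in $\cK(M)$, and let $\dist(x,\Omega)\lesssim\lambda^{-5/2}$. Let $\mathcal B=B(x,C_0\lambda^{-5/2})$ with $C_0$ large. If $|\nabla^nF|\lesssim\lambda^{2n+C}$ on $\mathcal B$, then
\[
|F(x)|\lesssim\sup_{\Omega\cap\mathcal B}|F|+\lambda^{C-n/2}.
\]
\end{lemma}

\begin{proof}
On $\mathcal B$, the function $F$ is within $O(\lambda^{C-n/2})$ of a polynomial of degree less than $n$. The set $\Omega\cap\mathcal B$ contains a ball of comparable radius, and all norms on such polynomials are equivalent.
\end{proof}

\subsection{The regularized solutions}
Apply Lemma \ref{l:reg} to $U_0$, and replace $c_\lambda$ by $c_\lambda+\lambda^{-1}$. By \eqref{reg2} and \eqref{gap}, the functions $U_{0,\lambda}$ are bounded in $C^{1,1/3}\times C^{2/3}$ on their domains of definition. Also $r_{0,\lambda}\to r_0$ in $C^1$, and $|r_{0,\lambda}-r_0|\lesssim\lambda^{-2-2\gamma}$. For large $\lambda$, the restriction of $U_{0,\lambda}$ to $\{r_{0,\lambda}>0\}$ is thus a smooth state in $\cK(M')$, where $M'=M'(M)$. Let $U^\lambda=(r^\lambda,\nabla\phi^\lambda)$ be the smooth solution with these data, and let $\Omega_t^\lambda$ be its domain.

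We choose, in this order, $M_1\gg M'$ and $\varepsilon_0\ll1/M'$, then $\lambda_0$ large, then $T$ small. Implicit constants may depend on $M_1$, but not on $\lambda_0$ or $T$. Call $U^\lambda$ \emph{controlled} on a time interval if it exists there, stays in $\cK(M_1)$, and has $\|B\|_{L^q}\le\varepsilon_0$. By Theorem \ref{t:IT} and the choice of $T$, the solution $U^{\lambda_0}$ is controlled on $[0,T]$ and stays in $\cK(2M')$.

Suppose that $U^\lambda$ is controlled on $[0,T]$. By Theorem \ref{t:IT}(b) and \eqref{reg1},
\begin{equation}\label{high}
\|U^\lambda(t)\|_{\cH^{2i}}\lesssim_i\lambda^{2i-2k}c_\lambda,\qquad i\ge m .
\end{equation}
Since $\cH^{2i+2\lceil k_0\rceil}\subset C^i$, interpolation with the $L^\infty$ bound gives $\|U^\lambda\|_{C^i_x}\lesssim_i\lambda^{2i+2}$ for all $i$. The equations convert time derivatives into space derivatives, and the resulting products are bounded by the same interpolation. Hence $|\partial_{t,x}^i\phi^\lambda|\lesssim_i\lambda^{2i+2}$.

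Any two points of the space-time domain are joined in it by a path of length comparable to their distance: follow a particle, then move at fixed time. So we may apply Whitney's extension theorem \cite[Chapter VI]{St} after dilating $(t,x)$ by $\lambda^2$. It gives an extension $\tilde\phi^\lambda$ to $\R^{1+d}$ such that
\[
\tilde U^\lambda=(\tilde r^\lambda,\tilde v^\lambda):=\big(-\partial_t\tilde\phi^\lambda-\tfrac12|\nabla\tilde\phi^\lambda|^2,\ \nabla\tilde\phi^\lambda\big)
\]
extends $U^\lambda$ and satisfies $|\partial^i_{t,x}\tilde U^\lambda|\lesssim\lambda^{2i+C}$ for $i\le n+2$. Let $\cN^\lambda_t$ be the $C\lambda^{-5/2}$-neighborhood of $\Omega^\lambda_t$. The extension has three properties.

\begin{enumerate}
\item[(a)] \emph{The residual $\mathcal R=\partial_t\tilde r^\lambda+\tilde v^\lambda\cdot\nabla\tilde r^\lambda+\kappa\tilde r^\lambda\nabla\cdot\tilde v^\lambda$ is negligible on $\cN^\lambda_t$.} Indeed, it vanishes on $\Omega^\lambda_t$, and Lemma \ref{l:thin} applies.

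\item[(b)] \emph{On $\cN^\lambda_t\setminus\Omega^\lambda_t$ we have $\tilde r^\lambda\approx-\dist(\cdot,\Omega^\lambda_t)$.} Interpolating between $C^1$ and $C^i$ gives $|\nabla^2r^\lambda|\lesssim\lambda^{9/4}$. By Lemma \ref{l:thin} this persists on $\cN^\lambda_t$, so $\nabla\tilde r^\lambda$ varies by $O(\lambda^{-1/4})$ across the layer.

\item[(c)] \emph{Let a state in $\cK(CM_1)$ have domain $\Omega\subset\cN^\lambda_t$, and let its defining function satisfy $|r-\tilde r^\lambda|\lesssim\lambda^{-5/2}$ on $\Omega$. Then $\|\tilde U^\lambda(t)\|_{\cH^{2m}(\Omega)}\lesssim\lambda^{2m-2k}c_\lambda$.} Where $r\gg\lambda^{-5/2}$, we are in $\Omega^\lambda_t$ by (b) and $r\approx r^\lambda$, so \eqref{high} applies. The remaining layer contributes $O(\lambda^{-5m/2}\lambda^{4m+C})$, which is at most $\lambda^{2m-2k-1}$ for large $m$.
\end{enumerate}

\subsection{Difference estimates}
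On $\Omega^{2\lambda}_t$ define
\[
\psi=\phi^{2\lambda}-\tilde\phi^\lambda,\qquad W^\lambda=(s,w)=U^{2\lambda}-\tilde U^\lambda .
\]
We prove by induction on $\lambda\ge\lambda_0$ that $U^{2\lambda}$ is controlled on $[0,T]$, and that
\begin{equation}\label{boot}
\sup_{\Omega_t^{2\lambda}}\dist(\cdot,\Omega^\lambda_t)\le\lambda^{-5/2},\qquad\|s\|_{L^\infty}\le\lambda^{-5/2},\qquad\|S_\lambda(W^\lambda)\|_{L^q}\le1 .
\end{equation}
By Lemmas \ref{l:reg} and \ref{l:thin}, these hold strictly for a short time, and $\|W^\lambda(0)\|_\cH\lesssim\lambda^{-2k}c_\lambda$. Assume that they hold, and that $U^{2\lambda}$ is controlled, on $[0,T']$ with $T'\le T$. By continuity and Theorem \ref{t:IT}(a), it suffices to improve all these bounds.

By \eqref{high} and (c), $\|W^\lambda\|_{\cH^{2m}}\lesssim\lambda^{2m-2k}c_\lambda$. Subtracting the equations shows that $(\psi,s)$ solves \eqref{sys} on the background $U^{2\lambda}$, with
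\[
f=\tfrac12|w|^2,\qquad g=w\cdot\nabla s+\kappa s\nabla\cdot w-\mathcal R .
\]
We have $|Q|_\alpha\le\lambda^2|Q|_{\alpha+1}$, so \eqref{bern} with $p=\infty$ gives
\[
\|w\|_{L^2_\alpha}\lesssim\lambda\big(\|W^\lambda\|_\cH+\lambda^{-2k}c_\lambda\big).
\]
Together with (a), this implies
\[
\|(g,\nabla f)\|_\cH\lesssim\big(1+S_\lambda(W^\lambda)\big)\big(\|W^\lambda\|_\cH+\lambda^{-2k}c_\lambda\big).
\]
Now \eqref{energy}, \eqref{boot} and Gronwall's inequality yield
\begin{equation}\label{diff}
\|W^\lambda\|_{L^\infty\cH}+\lambda^{-2m}\|W^\lambda\|_{L^\infty\cH^{2m}}+\|(g,\nabla f)\|_{L^1\cH}\lesssim\lambda^{-2k}c_\lambda .
\end{equation}
From Proposition \ref{p:rough} with \eqref{gap}, and from \eqref{bern}, we deduce
\begin{equation}\label{gain}
\|S_\lambda(W^\lambda)\|_{L^q}\lesssim\lambda^{-\varepsilon},\qquad\|\nabla^is\|_{L^\infty}+\lambda^{-1}\|\nabla^iw\|_{L^\infty}\lesssim\lambda^{2i-2-2\gamma}\quad(i\le2).
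\end{equation}
Since $2\gamma>\frac12$ and $\lambda_0$ is large, this improves the last two bounds in \eqref{boot}. At a point of $\Omega_t^{2\lambda}\setminus\Omega_t^\lambda$ we have $\tilde r^\lambda\ge-\|s\|_{L^\infty}$, so (b) improves the first.

\subsection{Closing the bootstrap}
By \eqref{boot}, $\Omega_t^{2\lambda}\subset\cN^\mu_t$ for $\lambda_0\le\mu\le\lambda$. On $\Omega^{2\lambda}_t$ we write
\[
U^{2\lambda}=\tilde U^{\lambda_0}+\sum_{\lambda_0\le\mu<\lambda}(\tilde U^{2\mu}-\tilde U^\mu)+W^\lambda .
\]
By Lemma \ref{l:thin}, the derivatives of $\tilde U^{2\mu}-\tilde U^\mu$ of order at most two are bounded there by the suprema of those of $W^\mu$, up to negligible errors. So \eqref{gain} shows that the terms after the first contribute $O(\lambda_0^{-\varepsilon})$ to $\|B\|_{L^q}$. They contribute $O(\lambda_0^{2/3-2\gamma})$ to the $C^{1,1/3}\times C^{2/3}$ norm.

The first term contributes at most $C(\lambda_0)T^{1/q}$ to $\|B\|_{L^q}$. To bound its H\"older norm, consider Stein's extension \cite[Chapter VI]{St} of $U^{\lambda_0}(t)\in\cK(2M')$. It has H\"older norm at most $C(M')$, and its derivatives of order $i$ are $O(\lambda_0^{2i+C})$. By Lemma \ref{l:thin}, it differs negligibly from $\tilde U^{\lambda_0}$ in $C^2(\cN^{\lambda_0}_t)$. With our choice of constants, $U^{2\lambda}$ therefore has $\|B\|_{L^q}\le\varepsilon_0/2$ and H\"older norm at most $M_1/2$.

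Finally, the flow of $U^{2\lambda}$ satisfies $|D\eta_t-\mathrm{Id}|\le2\varepsilon_0$. As $\varepsilon_0M'\ll1$, it is bi-Lipschitz with constants close to $1$. Together with $r(t,\eta_t)=r(0)J^{-\kappa}$, this gives part (i) of the definition of $\cK(2M')$. All the bounds are improved, and the induction is complete.

\subsection{The rough solution}
The set $\{r^\lambda>2\lambda^{-5/2}\}$ is connected. By \eqref{boot} it meets $\Omega^{2\lambda}_t$ but not its boundary, so it lies in $\Omega_t^{2\lambda}$. The extensions by zero thus satisfy $|r^{2\lambda}-r^\lambda|\lesssim\lambda^{-5/2}$, and they converge to some $r$. Its domain $\Omega_t$ lies in every $\cN^\lambda_t$, and $|r-\tilde r^\lambda|\lesssim\lambda^{-5/2}$ there. By the previous subsection, the series
\[
U=\tilde U^{\lambda_0}+\sum_{\mu\ge\lambda_0}(\tilde U^{2\mu}-\tilde U^\mu)
\]
converges on $\Omega_t$ in $L^\infty_t(C^{1,1/3}\times C^{2/3})$ and in $L^q_t(C^{1,1/2}\times C^1)$. Its sum solves \eqref{euler} with data $U_0$, stays in $\cK(CM_1)$, and has $B\in L^q\subset L^2$. Uniqueness is Theorem \ref{t:IT}(c).

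By (c), the $\mu$-th term of the series is $O(\mu^{2m-2k}c_\mu)$ in $\cH^{2m}(\Omega_t)$. To estimate it in $\cH(\Omega_t)$, apply \eqref{diff} and \eqref{bern} with $p=\infty$ on the cells of $\Omega^{2\mu}_t$. Extend these pointwise bounds to $\Omega_t$ by Lemma \ref{l:thin}, and sum over the cells. The result is $O(\mu^{-2k}c_\mu)$. Hence \eqref{J} gives
\begin{equation}\label{tail}
\sup_{t\le T}\|U(t)-\tilde U^\lambda(t)\|^2_{\cH^{2k}(\Omega_t)}\lesssim\sum_{\mu\ge\lambda}c_\mu^2 .
\end{equation}
Since $\tilde U^\lambda\in C^n(\R^{1+d})$, this proves the uniform $\cH^{2k}$ bound and the continuity of $U$ in time.

\subsection{Continuous dependence}
Let $U_{0,j}\to U_0$ in $\mathbf H^{2k}$, all satisfying the hypotheses of the theorem. For smooth $V$, \eqref{env} gives
\[
c_\mu(U_{0,j})\le c_\mu(U_{0,j}-V)+C_V\mu^{2k-2m}.
\]
By the definition of convergence, the tails in \eqref{tail} are therefore uniformly small:
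\[
\epsilon_\lambda^2:=\limsup_j\sum_{\mu\ge\lambda}\big(c_\mu(U_{0,j})+\mu^{-1}\big)^2\longrightarrow0\qquad\text{as }\lambda\to\infty .
\]
Any subsequence has a further subsequence along which, for every $\lambda$, the functions $\tilde U_j^\lambda$ converge in $C^{2m}_{\rm loc}(\R^{1+d})$ to some $V^\lambda$. Along it the solutions $U_j$ converge uniformly to a solution in the uniqueness class with data $U_0$, which must be $U$.

The bounds for the terms of the series pass to the limit, so $\sup_t\|U-V^\lambda\|_{\cH^{2k}}\lesssim\epsilon_\lambda$. By \eqref{tail} we also have
\[
\limsup_j\,\sup_t\|U_j-V^\lambda\|_{\cH^{2k}(\Omega_{j,t})}\lesssim\epsilon_\lambda .
\]
After mollifying $V^\lambda$, this is convergence in $\mathbf H^{2k}$, uniformly in $t$. Theorem \ref{t:lwp} is proved. \qed

\begin{thebibliography}{99}
\bibitem{Ai} A. Ai, \emph{Low regularity solutions for gravity water waves}, Water Waves 1 (2019); arXiv:1712.07821.
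\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{Strichartz estimates and the Cauchy problem for the gravity water waves equations}, Mem. Amer. Math. Soc. 256 (2018).
\bibitem{Av1} O.-N. Avadanei, \emph{Strichartz estimates and gallery waves for the irrotational compressible Euler equation in a vacuum setting}, arXiv preprint, first posted April 2025.
\bibitem{Av2} O.-N. Avadanei, \emph{Counterexamples to Strichartz estimates for general irrotational compressible Euler backgrounds and positive estimates for a spherical isotropic background solution}, arXiv:2611.19555.
\bibitem{BC} H. Bahouri, J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem{BGX} H. Bahouri, P. G\'erard, C.-J. Xu, \emph{Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg}, J. Anal. Math. 82 (2000).
\bibitem{BeL} J. Bergh, J. L\"ofstr\"om, \emph{Interpolation Spaces}, Springer, 1976.
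\bibitem{BL} N. Burq, M. Latocca, \emph{Strichartz estimates for a class of Baouendi--Grushin operators}, Rev. Mat. Iberoam. 42 (2026), 903--920.
\bibitem{CS} D. Coutand, S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012).
\bibitem{IT} M. Ifrim, D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 41 (2024), 405--495. Theorem numbers refer to arXiv:2007.05668.
\bibitem{Iv} O. Ivanovici, \emph{Counterexamples to Strichartz estimates for the wave equation in domains}, Math. Ann. 347 (2010).
\bibitem{JM} J. Jang, N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
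\bibitem{LL} S. Liu, T. Luo, \emph{Physical vacuum problems for the full compressible Euler equations: low-regularity Hadamard-style local well-posedness}, arXiv:2411.17153.
\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.
\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.
\bibitem{Ta} D. Tataru, \emph{Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation}, Amer. J. Math. 122 (2000).
\bibitem{Wl} J. Wloka, \emph{Partial Differential Equations}, Cambridge Univ. Press, 1987.
\end{thebibliography}
\end{document}
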